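\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{The Tits alternative for algebraic germs and Nash diffeomorphisms in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
A group of algebraic power series under composition, over a field of characteristic zero, is shown to be metabelian or to contain a nonabelian free group. It follows that every group of Nash diffeomorphisms of the circle, the interval or the line is virtually solvable or contains a nonabelian free group. This settles the Nash case of the problem of the Tits alternative for real analytic diffeomorphisms in dimension one.
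\end{abstract}

\section{Introduction and preliminaries}

A linear group in characteristic zero is virtually solvable or contains a nonabelian free group \cite{Tits}. For groups of smooth diffeomorphisms of the circle this is false, because Thompson's group $F$ has no such free subgroup \cite{BS} and acts smoothly \cite{GS}. Whether it is true for real analytic diffeomorphisms is a well-known question, usually attributed to Ghys; see \cite{Ghys} for background. A theorem of Margulis \cite{Margulis} reduces the question to groups with a fixed point, and so to groups of germs.

We give a positive answer when the germs are algebraic, and hence for Nash (analytic and semialgebraic) diffeomorphisms. Our proof depends on the Galois theory of function fields, and the general analytic question remains open.

The closest earlier results known to us concern particular generators, or semigroups. White \cite{White} proved that $x+1$ and $x^p$ generate a free group when $p$ is an odd prime. Cohen \cite{Cohen} extended this to translations and rational powers, and Panazzolo \cite{Panazzolo} obtained normal forms for compositions of M\"obius maps and exponentials. The use of field extensions to show that a word is nontrivial comes from this work. Alternatives for semigroups of rational functions are proved in \cite{BHPT} and \cite{Beaumont}. We also use the graph of a correspondence, studied in \cite{HalP}, \cite{Krish} and \cite{Bellaiche}. The idea of controlling that graph by intersection theory is due to Hallouin and Perret \cite{HalP}.

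Section 2 contains the main theorem and a first reduction. Sections 3 to 6 carry out the proof, and section 7 treats diffeomorphisms.

\vspace{2mm}
\noindent
Here is our notation. Let $\Omega$ be the algebraic closure of $\C(x)$ in the field of Puiseux series. A {\em function field} is a subfield $L\subset\Omega$ which is finitely generated and of transcendence degree one over $\C$. Its smooth projective curve is $Y_L$, of genus $g_L$. Up to a common factor, there is a unique choice of positive numbers $\deg L$ such that $\deg L'=[L':L]\deg L$ whenever $L\subset L'$. Put $\chi(L)=(2g_L-2)/\deg L$.

A {\em place} is a compatible choice of a point on every $Y_L$. We identify a point of $Y_L$ with the set of places over it. The group $\Gal(\Omega/L)$ is transitive on this set, and the stabilizer of a place $v$ is the inertia group $I(v/L)$. For $L\subset L'$, the elements of $I(v/L)$ have exactly $e_v(L'/L)$ distinct restrictions to $L'$, where $e_v$ is the ramification index. In particular $L'/L$ is unramified at $v$ if and only if $I(v/L)$ fixes $L'$.

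Let $\mu_L$ be the measure on places which gives a point $z\in Y_{L'}$, for $L'\supset L$, the mass $e_z(L'/L)/\deg L'$. The definition and the Riemann--Hurwitz formula give
\begin{equation}\label{RH}
d\mu_{L'}=\frac{d\mu_L}{e_v(L'/L)},\qquad
\chi(L')-\chi(L)=\int\Big(1-\frac1{e_v(L'/L)}\Big)\,d\mu_L .
\end{equation}

The Castelnuovo--Severi inequality says that a divisor of bidegree $(d_1,d_2)$ on a product of two curves has self-intersection at most $2d_1d_2$ (Exercise V.1.9 of \cite{Hartshorne}). We need three consequences.

\begin{Lemma}\label{CS}
Let $L,B$ be function fields, $d_1=[LB:L]$ and $d_2=[LB:B]$. Let $O$ be the set of the $d_2$ restrictions to $L$ of elements of $\Gal(\Omega/B)$.
\newline
(i) $\chi(LB)\le\chi(L)+\chi(B)+2d_2/\deg L$.
\newline
(ii) Fix any function field $F$, and let $n(v)$ be the number of elements of $O$, other than the inclusion, which are restrictions of elements of $I(v/F)$. Then $\int n\,d\mu_L\le\chi(L)+2d_2/\deg L$.
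\newline
(iii) Let $S\subset Y_L$ and $S'\subset Y_B$ be finite. Write $e_1,e_2$ for ramification indices over $L,B$, and put
$$H=\sum\min\big(e_1(z)e_2(z'),\,e_1(z')e_2(z)\big),$$
the sum being over ordered pairs $z,z'\in Y_{LB}$ above a common point of $S\times S'$. Then $H\le 2d_1d_2+d_1(|S|+2g_L-2)$.
\end{Lemma}
\begin{proof}
Let $Z$ be the image of $Y_{LB}$ in $Y_L\times Y_B$. The composite of $Z$ with its transpose is $d_1\Delta+R$, where $\Delta$ is the diagonal of $Y_L\times Y_L$ and $R$ is effective and does not contain $\Delta$. This composite has intersection number $Z^2$ with $\Delta$. Hence $R\cdot\Delta\le2d_1d_2+d_1(2g_L-2)$.

Let $v$ lie over $y\in Y_L$, and let $t\in L$ be a local parameter at $y$. For $\xi\in O$ put $c_v(\xi)=\min(1,v(\xi t)/v(t))$ if $\xi$ pulls $v$ back to $y$, and $c_v(\xi)=0$ otherwise. The Puiseux branches of $R$ over $y$ are indexed by an extension to $LB$ of the expansion of $L$ in $t$, together with some $\xi\neq{\rm id}$ in $O$. A branch through $(y,y)$ contributes ${\rm ord}_t(\xi t-t)\ge c_v(\xi)$ to $R\cdot\Delta$. Dividing by $\deg LB$, we get
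\begin{equation}\label{Lef}
\int\sum_{\xi\ne{\rm id}}c_v(\xi)\,d\mu_L\le\chi(L)+2d_2/\deg L .
\end{equation}
Restrictions of inertia elements have $c_v=1$, which gives (ii).

Suppose $v$ lies over $z$, and $z'$ has the same image as $z$ in $Y_L\times Y_B$. Exactly $e_2(z')$ embeddings of $LB$ over $B$ pull $v$ back to $z'$. For each of them $v(\xi t)/v(t)=e_1(z')e_2(z)/(e_1(z)e_2(z'))$. Also $\mu_L(z)=e_1(z)/\deg LB$. So (\ref{Lef}) gives (iii), the term $d_1|S|$ accounting for $\xi={\rm id}$. Keeping only the terms with $z'=z$ gives (i).
\end{proof}

Let $\A$ be the group, under composition, of series $x+a_2x^2+\cdots\in\C[[x]]$ which are algebraic over $\C(x)$. An element $x+ax^{p+1}+\cdots$ with $a\ne0$ has {\em level} $p$. The following facts are standard. Roots in $\A$ are unique when they exist. The commutator of elements of levels $p\neq q$ has level $p+q$, and a nontrivial commutator of elements of level $p$ has level greater than $p$. Thus a nonabelian subgroup of $\A$ has elements of arbitrarily high level, trivial centre, and nonabelian commutator subgroup.

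The group $\A$ acts on $\Omega$ by $\gamma u=u\circ\gamma^{-1}$. If $\gamma$ has level $p$ and the first nonconstant term of $u$ has exponent $q$, then the first term of $u\circ\gamma-u$ has exponent $p+q$. So $\gamma$ is determined by its restriction to any function field. Call $\gamma$ {\em balanced} if $\deg\gamma L=\deg L$. The ratio of these two numbers is independent of $L$ and multiplicative in $\gamma$. Hence the balanced elements form a group containing all commutators.

\begin{Lemma}\label{tidy}
For $f\in\A$ there are a function field $K$ and an integer $d\ge1$ such that $[K\cdot f^nK:K]=d^n$ for all $n\ge0$.
\end{Lemma}
\begin{proof}
The group ${\rm Aut}(\Omega/\C)$ is totally disconnected and locally compact, and its compact open subgroups are the groups $\Gal(\Omega/K)$ (section 6.3 of \cite{Shimura}). By Willis's theory of tidy subgroups \cite{Willis}, \cite{Moller}, for every element $f$ of such a group there is a compact open subgroup $V$ with $[V:V\cap f^nVf^{-n}]=[V:V\cap fVf^{-1}]^n$ for all $n\geq 0$.
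\end{proof}

The integer $d$ does not depend on $K$. We call it the {\em scale} of $f$.

\section{Free subgroups of groups of algebraic germs}

Our main result is:

\begin{Theorem}\label{main}
Let $\Gamma$ be a group, under composition, of algebraic power series $a_1x+a_2x^2+\cdots$, $a_1\neq0$, over a field of characteristic zero. Then $\Gamma$ is metabelian or contains a free group of rank two.
\end{Theorem}

It will follow from a more precise statement.

\begin{Proposition}\label{free}
Let $f,h\in\A$ be balanced elements which do not commute, and suppose $f$ has scale at least $2$. Then $f^n$ and $hf^nh^{-1}$ freely generate a free group for all large $n$.
\end{Proposition}

The plan is to follow a word letter by letter, adjoining the translate of $K$ by each prefix, and to show that the last translate is not contained in the compositum of the earlier ones. There are three steps.

Step I (section 4) finds finitely many inertia groups which generate enough monodromy for one application of $f$. Step II (section 5) shows that the towers of fields on the two sides of a letter $h^{\pm1}$ are independent above a bounded height. Step III (section 6) shows, by induction on the word, that the inertia groups can be chosen to fix all the earlier fields. The estimates used in all three steps are in section 3.

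We first find an element to which Proposition \ref{free} applies. The argument is a first order computation of an \'Ecalle--Voronin invariant (see \cite{Voronin}).

\begin{Lemma}\label{horn}
Every nonabelian subgroup of $\A$ has an element of scale at least $2$.
\end{Lemma}
\begin{proof}
Suppose $f\ne1$ has scale $1$. Then $f$ induces a nontrivial automorphism of $Y_K$ having a fixed point with derivative $1$. This must be a translation of $\mathbb P^1$, so $z\circ f=z+1$ for some $z\in\Omega$. If $f$ has level $p$, then $z$ has leading exponent $-p$. Choose $g$ in the group of level $q>2p$. In the coordinate $z$, the element $F=f^a\circ g$ is
$$F(z)=z+a+\eta(z),\qquad \eta(z)\sim bz^{-\theta},\quad b\ne0,\quad\theta=q/p-1>1,$$
where $\eta$ does not depend on $a$. We regard elements of $\Omega$ as convergent Puiseux series in $1/z$, and so as holomorphic functions near infinity in the upper half plane.

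Take $a$ large. For ${\rm Im}\,z>a$ the whole orbit of $z$ is defined, and $F^n(z)=z+na+O(a^{-\theta})$ uniformly in $n\in\Z$. So $G(z)=\sum_{n\in\Z}\eta(F^nz)$ is holomorphic there.

If $F$ has scale $1$, then $u\circ F=u+1$ for some $u\in\Omega$, and $\psi=au-z$ satisfies $\psi\circ F-\psi=-\eta$. The first nonconstant term of $\psi$ is then a multiple of $z^{1-\theta}$, which tends to zero. Hence $G(z)$ telescopes to zero when ${\rm Im}\,z$ is large, and $G$ vanishes identically. But as $a\to\infty$, the Lipschitz summation formula gives
$$a^\theta G(2ia)\longrightarrow b\sum_{n\in\Z}(n+2i)^{-\theta}
=b\,\frac{(-2\pi i)^\theta}{\Gamma(\theta)}\sum_{m\ge1}m^{\theta-1}e^{-4\pi m}\ne0 .$$
So $F$ has scale at least $2$ for large $a$.
\end{proof}

Theorem \ref{main} now follows from Proposition \ref{free}. We may assume that $\Gamma$ is finitely generated. Its coefficients then lie in a finitely generated field, which we embed in $\C$. If $\Gamma$ is not metabelian, then $\Gamma'$ is a nonabelian subgroup of $\A$, so $\Gamma''$ is a nonabelian group of balanced elements. Take $f\in\Gamma''$ from Lemma \ref{horn}, and $h\in\Gamma''$ not commuting with $f$.

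\vspace{2mm}
\noindent
Until the end of section 6 we fix $f,h$ as in Proposition \ref{free}, and $K,d$ as in Lemma \ref{tidy}. We normalize $\deg K=1$. Write $K_i=f^iK$, $K_{[i,j]}=K_i\cdots K_j$, $\mu_{[i,j]}=\mu_{K_{[i,j]}}$ and $\chi_n=\chi(K_{[0,n]})$. Counting degrees shows that $K_{[i,j]}=K_iK_j$ has degree $d^{j-i}$, and that $K_{[i,s]}$ and $K_{[s,j]}$ are linearly disjoint over $K_s$ for $i\le s\le j$.

\section{The graph of a correspondence}

Form a directed graph whose vertices are the points of $C=Y_K$ and whose edges are the points of $Y_{K_{[0,1]}}$. An edge $z$ goes from its image in $Y_{K_0}$ to its image in $Y_{K_1}$, the latter curve being identified with $C$ by $f$. Let $e_0(z),e_1(z)$ be the two ramification indices. A place $v$ determines a path, with vertices $a_i(v)$, $i\in\Z$.

Fix a finite set $\Sigma$ containing both ends of every edge with $e_0e_1>1$. Every vertex has at most $d$ incoming and $d$ outgoing edges, with equality outside $\Sigma$.

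\begin{Definition}
A path with vertices $a_0,\dots,a_t$ is {\em clean} if none of $a_0,\dots,a_{t-1}$ is in $\Sigma$. A vertex is {\em safe} if the clean paths starting there have infinitely many endpoints. For $S\subset C$, let $\Phi_t(S)$ be the set of vertices from which every clean path of length $t$ ends in $S$.
\end{Definition}

Thus $\Phi_{t+u}=\Phi_t\Phi_u$ and $|\Phi_1(S)|\le|S|+|\Sigma|$. Define operators on functions on $C$ by
$$T\phi(b)=\frac1d\sum_{z:a\to b,\ a\notin\Sigma}\phi(a),\qquad
M\phi(b)=\frac1d\sum_{z:a\to b}\sqrt{e_0(z)e_1(z)}\,\phi(a).$$
We have $0\le T\le M$ entrywise, and $M-T$ has finitely many nonzero entries. The operator $T$ has norm at most $1$ on $\ell^1$ and $\ell^\infty$. Both operators have norm at most $1$ on $\ell^2$, by Cauchy--Schwarz. An unmarked norm is the $\ell^2$ norm.

Put $\rho_a(t)=\|T^t\delta_a\|_1$. This is $d^{-t}$ times the number of clean paths of length $t$ from $a$. Everything in this section also applies to the reversed graph, which is the graph of $f^{-1}$. Reversal replaces $M$ by its adjoint.

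Above two points with ramification indices $e,e'$, a normalized fibre product has $\gcd(e,e')\le\sqrt{ee'}$ points. More precisely, the sum of $\sqrt{e_0e_1}$ over the points above a pair of edges is multiplicative under composition of correspondences. By induction,
\begin{equation}\label{count}
\mu_{[0,n]}\{v:a_0(v)=b_0,\dots,a_n(v)=b_n\}\le\prod_{i=1}^n\langle M\delta_{b_{i-1}},\delta_{b_i}\rangle .
\end{equation}

The next lemma is the only use of intersection theory in this section.

\begin{Lemma}\label{three}
Let $n$ be large and $m=\lceil2\log_2n\rceil$. There do not exist three nonzero functions $\phi_i$, with disjoint supports of total size at most $n$, such that $\|T^m\phi_i\|\ge0.9\|\phi_i\|$.
\end{Lemma}
\begin{proof}
Let $S$ be the union of the supports. Distinct clean paths of length $m$ give distinct points of the curve of $K_0K_m$. By Lemma \ref{CS}(iii),
$$\sum_{a\in S}\|T^m\delta_a\|^2\le2+(n+2g_K-2)/d^m .$$
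The left side is the squared Hilbert--Schmidt norm of $T^m$ on $\ell^2(S)$, so it would be at least $3(0.9)^2=2.43$.
\end{proof}

We write $\log^\kappa n$ for $(\log n)^\kappa$.

\begin{Lemma}\label{shrink}
Given $\kappa_1\ge2$, put $Q(s)=\exp(\log^{\kappa_1}s)$. There is $\kappa_2$ such that, for all large $n$, some $s\in[n,\exp(\log^{\kappa_2}n)]$ has the following property for both orientations of the graph. If $|S|\le Q(s)$, then $|\Phi_t(S)|\le2\max(|S|,s)$ for all $t$, and $|\Phi_t(S)|\le2s$ for all $t$ beyond a bound $t_0(s)$.
\end{Lemma}
\begin{proof}
Let $s_1=n$, $s_{i+1}=Q(s_i)^2$ and $m=\lceil2\log_2s_6\rceil$. Then $m$ is bounded by a power of $\log n$. Call $i\le5$ exceptional if there is $S$ with $s_i\le|S|\le Q(s_i)$ and $|\Phi_m(S)|>0.9|S|$.

In that case let $\phi_i$ be the indicator of $\Phi_m(S)$. The function $T^m\phi_i$ is supported in $S$ and has sum at least $|\Phi_m(S)|-m|\Sigma|$. So $\|T^m\phi_i\|\ge(\sqrt{0.9}-o(1))\|\phi_i\|$. The supports for different $i$ have very different sizes, so we can make them disjoint at a relative cost $o(1)$. By Lemma \ref{three}, each orientation has at most two exceptional indices.

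Take $s=s_i$ with $i$ exceptional for neither. Then $\Phi_m$ reduces sizes in $[s,Q(s)]$ by a factor $0.9$, and in $m$ steps no size grows by more than $m|\Sigma|=o(s)$. Both assertions follow.
\end{proof}

\begin{Lemma}\label{escape}
There is $\kappa$ such that the following holds for all large $n$. If $a$ is safe, $|S|\le n$ and $t\ge\log^\kappa n$, then $a\notin\Phi_t(S)$.
\end{Lemma}
\begin{proof}
Let $Z_u$ be the set of endpoints of clean paths from $a$ of length at most $u$.

\vspace{2mm}
\noindent
{\em Claim.} $|Z_t|>\exp(t^{1/4})$ for all large $t$, uniformly in $a$.

\noindent
{\em Proof.} Put $w(u)=|Z_{u+1}\setminus Z_u|$, which is at least $1$ as $a$ is safe. The function $T1_{Z_u}$ is at most $1_{Z_{u+1}}$ and has sum at least $|Z_u|-|\Sigma|$. Hence
$$\|T1_{Z_u}-1_{Z_u}\|_1\le(2+|\Sigma|)w(u).$$
Suppose $|Z_t|\le\exp(t^{1/4})$. Let $m$ be as in Lemma \ref{three} for this size, and let $1/\eta=200(2+|\Sigma|)m$. In each third of $[0,t)$, with midpoint $u_0$, there are $u<u_0<u'$ such that
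$$w(u)\le\eta|Z_{u_0}\setminus Z_{u+1}|,\qquad w(u')\le\eta|Z_{u'}\setminus Z_{u_0}|.$$
For otherwise $|Z_t|\ge(1+\eta)^{t/7}$, which is too large. The set $S'=Z_{u'}\setminus Z_u$ satisfies $\|T^m1_{S'}-1_{S'}\|_1\le|S'|/100$, so $\|T^m1_{S'}\|\ge0.99\|1_{S'}\|$. The three sets so obtained contradict Lemma \ref{three}. This proves the claim.

\vspace{2mm}
\noindent
By Lemma \ref{shrink} with $\kappa_1=2$, all the sets $\Phi_t(S)$ have size at most $2\exp(\log^{\kappa_2}n)$. Put $\kappa=4\kappa_2+4$. By the claim, for some $u\le\log^\kappa n$ the clean paths of length exactly $u$ from $a$ have more endpoints than that. If $a\in\Phi_t(S)$, these endpoints all lie in $\Phi_{t-u}(S)$, a contradiction.
\end{proof}

Components of the graph are taken without regard to orientation. For real finitely supported $\phi$ put
$$\mathcal E(\phi)=\|\phi\|^2-\langle M\phi,\phi\rangle
=\frac1{2d}\sum_{z:a\to b}\big(\sqrt{e_0(z)}\,\phi(a)-\sqrt{e_1(z)}\,\phi(b)\big)^2 .$$
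This form is unchanged by reversal, and $\|M\phi-\phi\|^2\le2\mathcal E(\phi)$. If $\phi$ is supported on infinite components, then for every $n\ge1$
\begin{equation}\label{flat}
\|\phi\|_\infty\le c\big(\|\phi\|/\sqrt n+\sqrt{n\mathcal E(\phi)}\big),
\end{equation}
with $c$ depending only on the graph. To see this, take a simple unoriented path of length $n$ from a given vertex. At one of its vertices $|\phi|\le\|\phi\|/\sqrt n$. Now sum the differences along the path, noting that only finitely many edges have $e_0e_1>1$.

\begin{Lemma}\label{scale}
Let $\Theta$ be a finite set of vertices in infinite components. There are pairs of integers $(\lambda,N)$, with $\lambda$ and $\log N/\log\lambda$ arbitrarily large, such that for both orientations:
\newline
(i) $\|M^t1_\Theta\|\le N^{-10}$ for $t\ge\lambda$;
\newline
(ii) $\rho_a(t)\ge1/\lambda$ for all safe $a\in\Theta$ and all $t\le2N$.
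\end{Lemma}
\begin{proof}
Let $P=(1+M)/2$ and $k=\kappa+5$.

\vspace{2mm}
\noindent
{\em Claim.} For arbitrarily large $u$, both orientations satisfy $\|P^{2u}1_\Theta\|<\exp(-\log^ku)$.

\noindent
{\em Proof.} Suppose this fails at a large $u$. Then for one orientation there is $t\in[u,2u)$ such that $\phi=P^t1_\Theta$ satisfies $\|\phi\|\ge\exp(-\log^ku)$ and $\|P\phi\|^2\ge(1-u^{-1/2})\|\phi\|^2$. Since $\|P\phi\|^2\le\|\phi\|^2-\mathcal E(\phi)/2$, we get $\mathcal E(\phi)\le2u^{-1/2}\|\phi\|^2$. By (\ref{flat}), and because $M-T$ has finitely many entries,
\begin{equation}\label{almost}
\|\phi\|_\infty+\|T\phi-\phi\|=O(u^{-1/8})\|\phi\| .
\end{equation}
Here $T$ may be taken for the original orientation, as $\mathcal E$ is unchanged by reversal.

Each application of $P$ adds $O(1)$ to the $\ell^1$ norm, so $\|\phi\|_1=O(u)$. Discarding the values less than $\|\phi\|^2/u^2$ therefore changes $\phi$ by $o(\|\phi\|)$. It leaves a support of size at most $\exp(\log^{k+1}u)$.

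If the claim is false, do this for a large $u_1$ and for $u_{i+1}=\lceil\exp(\log^{k+2}u_i)\rceil$, $i=1,2$. By the sup norm bound in (\ref{almost}), removing the earlier supports from each later function again has relative cost $o(1)$. The integer $m$ of Lemma \ref{three} is bounded by a power of $\log u_1$. So (\ref{almost}) contradicts that lemma, and the claim holds.

\vspace{2mm}
\noindent
For such $u$ put $\lambda=\lceil\exp(\log^{\kappa+2}u)\rceil$ and $N=\lceil\exp(\log^{\kappa+3}u)\rceil$. Entrywise $M^u\le(2u+1)P^{2u}$, so (i) holds for all $t\ge u$.

We have $\sum_b(1-\rho_b(u))\le u|\Sigma|$, so at most $2u|\Sigma|$ vertices have $\rho_b(u)<1/2$. By Lemma \ref{escape}, from a safe $a$ some clean path of length $O(\log^\kappa u)$ ends outside this set. Hence $\rho_a(u)\ge2/\lambda$. After time $u$, each step decreases $\rho_a$ by $\langle T^t\delta_a,1_\Sigma\rangle=O(N^{-10})$. This gives (ii).
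\end{proof}

Whenever we use Lemma \ref{scale}, we take $\lambda$ and $\log N/\log\lambda$ sufficiently large. The letter $c$ and the $O$-notation will refer to positive constants independent of $(\lambda,N)$.

\begin{Lemma}\label{Lambda}
There is a finite set $\Lambda\supset\Sigma$ of unsafe vertices with the following property. If an edge starts at a vertex which is safe or in $\Lambda$, then it ends at a vertex which is safe or in $\Lambda$.
\end{Lemma}
\begin{proof}
Any finite set of unsafe vertices lies in a finite set $U$ of unsafe vertices which clean paths cannot leave. At most $d|U|$ edges end in $U$, and at least $d(|U|-|\Sigma|)$ of them start in $U$. So at most $d|\Sigma|$ edges go from safe to unsafe vertices. Take their heads, the set $\Sigma$, and the unsafe successors of $\Sigma$, and close this finite set under clean paths.
\end{proof}

Finally we explain how to choose places along a word. For balanced $\gamma$, the {\em vertex of $v$ at $\gamma$} is the point of $Y_{\gamma K}\cong C$ under $v$. Let $\gamma_0,\dots,\gamma_n$ be balanced, let $k_s=\gamma_{s-1}^{-1}\gamma_s$, and let $P$ be a function field. Put $P_s=P\cdot\gamma_0K\cdots\gamma_sK$.

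\begin{Definition}
Step $s$ is {\em free over $P$} if $k_s=f^{\pm1}$ and $[P_s:P_{s-1}]=d$.
\end{Definition}

A step which is free over $P$ is free over any smaller field. If all the $k_s$ equal $f$, or all equal $f^{-1}$, then $\deg P_n\ge d^n$. In that case
\begin{equation}\label{few}
\text{at most } d\log\deg P_0 \text{ steps are not free over } P .
\end{equation}

Mark some of the free steps, and let a finite {\em target} $S_n\subset C$ be given. Define {\em forbidden sets} $S_s$ by descending induction. If step $s$ is marked, let $S_{s-1}=\Phi_1(S_s)$, for the orientation given by $k_s$. Otherwise let $S_{s-1}$ consist of $\Sigma$, the branch points of $K\cdot k_sK$ over $K$, and the vertices joined to $S_s$ by a point of the curve of $K\cdot k_sK$. In the second case
\begin{equation}\label{cost}
|S_{s-1}|\le|\Sigma|+\deg(K\cdot k_sK)\big(|S_s|+\chi(K\cdot k_sK)+2\big).
\end{equation}

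\begin{Lemma}\label{steer}
A point of $Y_{P_0}$ whose vertex at $\gamma_0$ is not in $S_0$ extends to a place at which $P_n/P_0$ is unramified, and whose vertex at each $\gamma_s$ is not in $S_s$.
\end{Lemma}
\begin{proof}
At a free step, $Y_{P_s}$ is the whole normalized fibre product of $Y_{P_{s-1}}$ with the curve of edges. So we may follow any edge out of the current vertex, and one of them avoids $S_s$. At an unmarked step any extension will do.
\end{proof}

\section{Inertia groups which generate a step}

Step I is the following statement.

\begin{Proposition}\label{witness}
There are $r\ge1$, a function field $E\supset K_{[0,r]}$, and finitely many points of $Y_E$, called {\em witnesses}, such that:
\newline
(i) $E$ is linearly disjoint from every $K_{[-n,0]}$ over $K_0$;
\newline
(ii) the vertex $a_0$ of each witness is safe in the reversed graph;
\newline
(iii) if $B\supset K_0$, and each witness extends to a place at which $B/K_0$ is unramified, then $[BK_{[0,r]}:BK_{[0,r-1]}]=d$.
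\end{Proposition}

We first show that there is enough ramification.

\begin{Lemma}\label{unbounded}
The sequence $\chi_n$ is unbounded.
\end{Lemma}
\begin{proof}
It is nondecreasing, so suppose that it converges. Let $e^+,e^-,e$ be the limits, possibly infinite, of the ramification indices over $K_0$ of $K_{[0,n]}$, $K_{[-n,0]}$, $K_{[-n,n]}$. As $\chi_{2n}-\chi_n\to0$, (\ref{RH}) and Fatou's lemma give $e^+=e=e^-$ almost everywhere.

On the places over a vertex $a$, the measure $\mu_K$ is a probability measure. By linear disjointness, $e^+$ and $e^-$ are independent for it. So $e$ is almost surely a constant $m(a)$. By (\ref{RH}), $m(a)=1$ for all but finitely many $a$. Thus $(C,m)$ is an orbifold, with punctures where $m=\infty$.

For an edge $z:a\to b$ we have $m(a)/e_0(z)=m(b)/e_1(z)$. Indeed, almost surely both are the limit of the ramification indices of $K_{[-n,n]}$ over $K_{[0,1]}$. So for a suitable orbifold structure on the curve of edges, both projections to $(C,m)$ are orbifold coverings. In the same way $K_{[0,n]}$ gives a connected covering of degree $d^n$. As $d\ge2$, the orbifold Euler characteristic of $(C,m)$ is not positive. Its universal cover is therefore the plane or the disc, and the branches of the correspondence lift to automorphisms of this cover.

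Since $f$ is tangent to the identity, the edge under the place $x=0$ is a loop at a vertex $a$, and the corresponding branch is $t\mapsto t+O(t^2)$ in a local coordinate $t$. Choose $t$ so that $w=t^{1/m(a)}$, or $w=\log t$ if $m(a)=\infty$, is a uniformizing coordinate. In the first case the lift is an automorphism $w+O(w^2)$ of a disc or plane centred at $0$. In the second it is a M\"obius map of the form $w+o(1)$ at infinity. Either way it is the identity. So the correspondence is the diagonal, contradicting $d\ge2$.
\end{proof}

\begin{Lemma}\label{increment}
There are a safe vertex $a$ and $c>0$ such that $\chi_{n+1}-\chi_n\ge c\rho_a(n)$ for all large $n$.
\end{Lemma}
\begin{proof}
By (\ref{RH}), $\chi_{n+1}-\chi_n$ is the total mass of the measure $\mu_{[0,n]}-\mu_{[-1,n]}$. Suppose that for some $n_0$ the extension $K_{[-1,n_0]}/K_{[0,n_0]}$ is ramified at a place whose vertex $a=a_{n_0}$ is safe. This ramification persists along every clean continuation of the path, and the inequality follows.

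Otherwise, by Lemma \ref{Lambda}, the measure is carried by places with $a_0\in\Sigma$ and $a_0,\dots,a_n\in\Lambda$. Let $X$ be the $f$-invariant set of places whose paths lie in the finite components meeting $\Sigma$. It contributes $\mu_{[0,n]}(X)-\mu_{[0,n+1]}(X)$, which is summable in $n$.

Restrict the matrix $M$ to the vertices of $\Lambda$ in infinite components. The result has spectral radius less than $1$, since a Perron eigenvector with eigenvalue $1$ would have $\mathcal E=0$, contrary to (\ref{flat}). So by (\ref{count}) the remaining contributions are also summable. This contradicts Lemma \ref{unbounded}.
\end{proof}

We turn to Proposition \ref{witness}. Let $\Lambda$ now be given by Lemma \ref{Lambda} for the reversed graph. Let $\Theta$ consist of the vertex of Lemma \ref{increment} and the vertices of $\Lambda$ in infinite components. Take $(\lambda,N)$ from Lemma \ref{scale}, and put $W=\lambda^5$ and $L=K_{[\lambda^4,W]}$. In the rest of this proof, ``safe'' refers to the reversed graph.

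Let $E_0$ be the Galois closure of $K_{[0,W]}$ over $K_0$. Choose $t\ge N$ such that the degree of $E_0K_{[-n,0]}$ over $K_{[-n,0]}$ is constant for $n\ge t$. Put $E_1=E_0K_{[-t,0]}$. Let $\mathcal W$ be the finite set of points of $Y_{E_1}$ which are ramified over $K_{[-t,0]}$, and for which $a_{-t},\dots,a_0\notin\Sigma$ and $a_{-t}$ is safe. Their inertia groups generate a subgroup of $\Gal(E_1/K_{[-t,0]})$. Let $B_0$ be its fixed field, and let $O$ be the set of restrictions to $L$ of elements of $\Gal(\Omega/B_0)$.

Call $v$ {\em regular} if $a_{-i}(v)\notin\Lambda$ for $0\le i\le N$. Write $e_v=e_v(K_{[0,W]}/K_0)$.

\vspace{2mm}
\noindent
{\em Claim 1.} If $v$ is regular, $e_v>1$ and $\tau\in I(v/K_0)$, then $\tau|_L\in O$.

\noindent
{\em Proof.} The path of $v$ meets $\Sigma$ at a positive time, so $a_0(v),\dots,a_{-N}(v)$ are safe. Put $P=K_{[0,W]}\cdot\tau K_{[0,W]}$. Consider the sequence $1,f^{-1},\dots,f^{-t}$ with target $\Lambda$, and mark all steps which are free over $P$. As $\deg P\le d^{2W}$, only $O(W)$ steps are unmarked, by (\ref{few}).

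Apply Lemma \ref{shrink} with $\kappa_1=2$ and $n=\exp(W^2)$. Each run of marked steps, and each unmarked step, multiplies $\max(|S|,s)$ by at most a constant, where $S$ is the current forbidden set. So all the forbidden sets have size at most $s^2=\exp(\lambda^{O(1)})$.

Among the first $N$ steps there is a run of at least $cN/W$ marked steps, starting at $f^{-i}$ say. By Lemma \ref{escape}, $a_{-i}(v)$ is not forbidden. Lemma \ref{steer} gives a place $v'$, agreeing with $v$ on $PK_{[-i,0]}$, whose path avoids $\Sigma$ at times $0,\dots,-t$ and ends outside $\Lambda$. Its endpoint is therefore safe, so $v'$ lies over a point of $\mathcal W$.

Write $v'=\sigma v$ with $\sigma\in\Gal(\Omega/P)$. Then $\sigma\tau\sigma^{-1}$ belongs to $I(v'/K_0)=I(v'/K_{[-t,0]})$, so it fixes $B_0$. It agrees with $\tau$ on $K_{[0,W]}$, which proves the claim.

\vspace{2mm}
\noindent
{\em Claim 2.} The integral of $(1-1/e_v)\,d\mu_K$ over the places which are not regular is $O(\lambda^2)$.

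\noindent
{\em Proof.} The finite components meeting $\Lambda$ contribute $O(1)$. For the rest, write the measure as $\sum_{j<W}(\mu_{[0,j]}-\mu_{[0,j+1]})$. The $j$th term is carried by places with $a_j\in\Sigma$. If $i\ge0$ is least such that $a_{-i}\in\Lambda$, then $K_{[-i,j]}/K_{[0,j]}$ is unramified. By (\ref{count}) and Lemma \ref{scale}(i), the total is at most
$$\sum_{i\le N,\ j<W}\langle M^{i+j}1_\Theta,1_\Theta\rangle=O(\lambda^2).$$

\vspace{2mm}
\noindent
Since $K_0L=K_{[0,W]}$, the elements of $I(v/K_0)$ have $e_v$ distinct restrictions to $L$, and $d\mu_L\ge d\mu_K/e_v$. Lemma \ref{CS}(ii) and the two claims give
$$2|O|/\deg L\ \ge\ \chi_W-\chi_0-O(\lambda^2)-\chi_{W-\lambda^4}.$$
By Lemmas \ref{increment} and \ref{scale}(ii), the right side is at least $c\lambda^3$. Hence
$$[B_0K_{[0,W]}:B_0]=|O|\ge d^{W-\lambda^4}>(d-1)^W .$$
So $[B_0K_{[0,s]}:B_0K_{[0,s-1]}]=d$ for some $s\le W$.

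Take $r=t+s$ and $E=f^tE_1$, with the translate of $\mathcal W$ as the set of witnesses. Parts (i) and (ii) hold by construction. For (iii), suppose that $B/K_{-t}$ is unramified at a place over each point of $\mathcal W$. The inertia groups of these places over $K_{-t}$ fix $BK_{[-t,0]}$, and their images generate $\Gal(E_1/B_0)$. So $E_1\cap BK_{[-t,0]}\subset B_0$, and step $s$ is free over $BK_{[-t,0]}$. This proves Proposition \ref{witness}.

\vspace{2mm}
\noindent
We apply the proposition to $f^\eps$ for $\eps=\pm1$, obtaining fields $E^\eps$. We may use the same $r$ for both. Indeed, replacing $E$ by $K\cdot fE$, and prolonging each witness backwards to a safe vertex, increases $r$ by one. Let $\Xi$ be the union of $\Sigma$ and the branch loci of $E^{\pm1}$ over $K$.

\section{Independence of two towers}

A {\em junction} is a triple $(k,\eps,\eps')$, with $k\in\A$ balanced and $\eps,\eps'=\pm1$. It has two {\em rays}, $\alpha_i=f^{\eps i}$ and $\beta_j=kf^{\eps'j}$ for $i,j\ge0$. Put $A_i=\alpha_0K\cdots\alpha_iK$ and $B_j=\beta_0K\cdots\beta_jK$. We abbreviate $\alpha_iE^\eps$ and $\beta_jE^{\eps'}$ to $\alpha_iE$ and $\beta_jE$.

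The {\em opposite} junction is $(k^{-1},\eps',\eps)$. Up to translation it exchanges the two rays. The {\em shifts} of the junction are the triples $(\alpha_i^{-1}\beta_j,\eps,\eps')$ with $i,j\ge0$.

\begin{Definition}
A junction is {\em transverse} if there is $R$ such that every step $s\ge R$ of the ray $\beta$ is free over $A_i\cdot\alpha_iE$ for every $i$, and the same holds for the opposite junction.
\end{Definition}

Step II is:

\begin{Proposition}\label{transverse}
Each of the junctions $(h^{\pm1},\eps,\eps')$ has a transverse shift.
\end{Proposition}

Let $\Theta$ now be the set of vertices $a_0$ of the witnesses for $f$ and $f^{-1}$. Take a new pair $(\lambda,N)$ from Lemma \ref{scale}. The data $r$, $E^{\pm1}$, $\Xi$ count as constants from now on. Call a junction {\em small} if $\log\deg(K\cdot kK)$ and $\chi(K\cdot kK)$ are at most $\lambda^7$. The junctions in the proposition are small.

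Consider a small junction. In this section $a_i(v)$ and $b_j(v)$ denote the vertices of $v$ at $\alpha_i$ and $\beta_j$. For $i,j\le N$ we define three sets.

For a witness $w$ of $E^\eps$, let $X_i(w)$ be the set of places over $\alpha_iw$ with $a_0,\dots,a_i\notin\Sigma$. By Proposition \ref{witness}(i),(ii) and Lemma \ref{scale}(ii),
\begin{equation}\label{big}
\mu_K(X_i(w))\ge c/\lambda .
\end{equation}

Let $U_j$ be the set of places at which $K\cdot kK$ is ramified over $K$, or for which one of $b_0,\dots,b_j$ is in $\Sigma$. Where $K\cdot kK$ is unramified over $K$ we have $\mu_K\le\mu_{kK}$. Moreover $\mu_{kK}=\mu_{\beta_sK}$ up to the first visit to $\Sigma$. So $\mu_K(U_j)=O(N)$. At any place of $X_i(w)\setminus U_j$, the extension $A_iB_j/\alpha_iK$ is unramified.

Let $D_j\subset[1,N]$ be the set of steps of the ray $\alpha$ which are not free over $B_j$. It increases with $j$. Define $D'_i$ symmetrically.

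Suppose $\lambda\le i\le N$ and $D_j$ does not meet $(i-\lambda,i]$. Given a point of the curve of $A_{i-\lambda}B_j$, each clean continuation of length $\lambda$ along $\alpha$ then has conditional probability $d^{-\lambda}$. So for every set $U$ of points of that curve, Lemma \ref{scale}(i) gives
\begin{equation}\label{overlap}
\mu_K(U\cap X_i(w))\le N^{-10}\mu_K(U).
\end{equation}
Taking $U=U_j$, and using (\ref{big}) and Proposition \ref{witness}(iii), we see that step $i+r$ is free over $B_j$. By induction, a run of $2\lambda$ free steps forces all later steps up to $N$ to be free. In other words:
\begin{equation}\label{gaps}
\text{if } s\in D_j,\text{ then } D_j \text{ meets every interval of } 2\lambda \text{ integers in } [1,s].
\end{equation}
In particular $\max D_0=O(\lambda^8)$, by (\ref{few}).

\begin{Lemma}\label{win}
A small junction with $D_N\cup D'_N\subset[1,\lambda^9]$ is transverse.
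\end{Lemma}
\begin{proof}
Let $R_1=\lambda^9+\lambda$. We prove the following, together with its counterpart for the opposite junction, by induction on $i+j$.

\vspace{2mm}
\noindent
(*) If $i\ge R_1$ and $j\ge0$, each $\alpha_iw$ extends to a place at which $A_iB_j\cdot\beta_jE$ is unramified over $\alpha_iK$.

\vspace{2mm}
\noindent
By Proposition \ref{witness}(iii), this gives the lemma with $R=R_1+r$.

Consider the sequence $\alpha_i,\dots,\alpha_0,\beta_0,\dots,\beta_j$, with $P=\alpha_iE$ and target $\Xi$. The steps along $\alpha$ are free, by Proposition \ref{witness}(i). The steps $s\in[R,j]$ of $\beta$ are free by the induction hypothesis for the opposite junction, applied to $(s-r,i)$. Mark all these steps. By Lemma \ref{shrink}, the forbidden sets at $\beta_s$ have size $O(1)$ for $s\ge\min(R,j)$.

Suppose $i>N$. By (\ref{cost}), the forbidden set at $\alpha_0$ has size at most $\exp(\lambda^{O(1)})$. By Lemma \ref{escape}, the vertex of $\alpha_iw$ is not forbidden. Now apply Lemma \ref{steer}.

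Suppose $i\le N$, and let $j'=\min(j,N)$. Enlarge $U_{j'}$ to a set $U$ by adding the places for which $b_{j'}$ is forbidden. Still $\mu_K(U)=O(N)$. By (\ref{big}) and (\ref{overlap}), there is a place in $X_i(w)\setminus U$. Restrict it to $\alpha_iE\cdot A_iB_{j'}$, and apply Lemma \ref{steer} from $\beta_{j'}$ onwards.
\end{proof}

We now show that the other small junctions have shifts in a fixed finite set. Put $W=\lambda^6$. For any junction, let $H$ be the sum in Lemma \ref{CS}(iii) for the fields $A_W$ and $B_W$, where $S$ and $S'$ are the sets of points whose paths meet $\Theta\cup\Sigma$. Call the junction {\em tight} if $H\ge3d_1d_2$. This condition is symmetric in the two rays.

\begin{Lemma}\label{tight}
Tight junctions are small, and there are only finitely many of them.
\end{Lemma}
\begin{proof}
We have $d_1=d_2$, $|S|=O(Wd^W)$ and $\chi_W=O(W)$. So Lemma \ref{CS}(iii) gives $d_2=O(Wd^W)$. Then $\log\deg A_WB_W=O(W)$, and $\chi(A_WB_W)=O(W)$ by Lemma \ref{CS}(i). As $K\cdot kK\subset A_WB_W$, the junction is small.

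Fix $\eps,\eps'$. Each junction gives an irreducible curve $Z$ in $Y_{A_W}\times Y_{B_W}$, which we identify with a fixed surface by means of $k$. The curve determines the restriction of $k$ to $K$ up to conjugacy over $A_W$. So it arises from only finitely many $k$.

For tight junctions $d_1$ is bounded. Hence there are finitely many possibilities for $d_1$ together with the lists of pairs $(e_1,e_2)$ over the points of $S\times S'$. Suppose $n$ distinct curves $Z_i$ have the same data. Two branches at a point, on which the coordinates vanish to orders $(e_1,e_2)$ and $(e_1',e_2')$, meet with multiplicity at least $\min(e_1e_2',e_1'e_2)$. So $Z_i\cdot Z_j\ge3d_1^2$ for $i\ne j$. By adjunction, $Z_i^2\ge-b$ for some $b$ depending only on $d_1$ and the surface. The Castelnuovo--Severi inequality for $\sum Z_i$ gives
$$3n(n-1)d_1^2-nb\le2n^2d_1^2 ,$$
which bounds $n$.
\end{proof}

\begin{Lemma}\label{lose}
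Suppose that a small junction has $t=\max(D_N\cup D'_N)>\lambda^9$. Then it has a tight shift $(\alpha_i^{-1}\beta_j,\eps,\eps')$ with $i+j>0$.
\end{Lemma}
\begin{proof}
By symmetry assume $t\in D_N$. Let $j$ be least with $t\in D_j$; then $j\ge1$. Computing $[A_tB_j:A_{t-1}B_{j-1}]$ in two ways shows that $j\in D'_t$. Hence $j\le t$, and $t\in D_t$.

For integers $p\in[t/(4\lambda),t/(2\lambda)]$, let $I_p=(2\lambda(p-1),2\lambda p]$, and let $j_p$ be least such that $D_{j_p}$ meets $I_p$. By (\ref{gaps}), the $j_p$ are nondecreasing and lie in $[1,t]$. So there is $p_0$ with $j_{p_0+\lambda^4}-j_{p_0}\le5\lambda^5$. We can then choose a set $\Pi$ of at least $\lambda^4/5$ even integers $p\in(p_0,p_0+\lambda^4]$ with $j_p-j_{p-1}\le20\lambda$.

For $p\in\Pi$ choose $i_p$ with $i_p+r\in D_{j_p}\cap I_p$. By Proposition \ref{witness}(iii), there is a witness $w_p$ such that $X_{i_p}(w_p)\subset U_{j_p}$. On the other hand, $D_{j_{p-1}-1}$ contains nothing beyond $2\lambda(p-2)$. So by (\ref{overlap}), the part of $X_{i_p}(w_p)$ in $U_{j_{p-1}-1}$ has measure $O(N^{-9})$.

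Remove that part. Remove also the places with $a_{i_q}\in\Theta$ for some $q<p$ in $\Pi$. As $i_p-i_q\ge\lambda$, these have measure $O(N^{-9})$ by Lemma \ref{scale}(i). We are left with a set $X_p$ such that $\mu_K(X_p)\ge c/\lambda$.

Put $i=2\lambda(p_0-1)>0$ and $j=j_{p_0}$. Define
$$L=\alpha_iK\cdots\alpha_{i+W}K,\qquad L'=\beta_jK\cdots\beta_{j+W}K,$$
and let $\nu=\mu_{\alpha_iK}$ and $\nu'=\mu_{\beta_jK}$. Let $S_p\subset Y_L$ be the set of points for which $a_i,\dots,a_{i_p}\notin\Sigma$, $a_{i_p}\in\Theta$, and $a_{i_q}\notin\Theta$ for all $q<p$ in $\Pi$. Let $S'_p\subset Y_{L'}$ be the set of points for which the first $s\ge j$ with $b_s\in\Sigma$ lies in $[j_{p-1},j_p]$.

The sets $S_p$ are pairwise disjoint, $\nu(S_p)=O(1)$ and $\nu'(S'_p)=O(\lambda)$. The set $X_p$ lies over $S_p\times S'_p$, and on $X_p$ we have $\mu_K=\nu\le\nu'$.

We use the notation of Lemma \ref{CS} for $L,L'$. If $z\in Y_{LL'}$ lies over $(y,y')$, then $\nu(z)=\nu(y)e_1(z)/d_1$ and $\nu'(z)=\nu'(y')e_2(z)/d_2$. Let $m(y,y')$ be the sum of $\min(\nu(z),\nu'(z))$ over all such $z$. Then the contribution of $(y,y')$ to $H/(d_1d_2)$ is at least $m(y,y')^2/(\nu(y)\nu'(y'))$. The sum of $m(y,y')$ over $S_p\times S'_p$ is at least $\mu_K(X_p)$. By Cauchy--Schwarz,
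$$\frac H{d_1d_2}\ \ge\ \sum_{p\in\Pi}\frac{\mu_K(X_p)^2}{\nu(S_p)\,\nu'(S'_p)}\ \ge\ c\lambda\ \ge\ 3 .$$
So the shift by $(i,j)$ is tight.
\end{proof}

Suppose that $(h^{\pm1},\eps,\eps')$ has no transverse shift. Applying Lemmas \ref{win}, \ref{tight} and \ref{lose} repeatedly, we obtain tight shifts by pairs $(i,j)$ with $i+j$ strictly increasing. Two of these junctions coincide. Hence $hf^ah^{-1}=f^b$ for some integers $a,b$, not both zero. Comparing the first nonlinear terms gives $a=b$. By uniqueness of roots, $h$ commutes with $f$. This contradiction proves Proposition \ref{transverse}.

\section{Arbitrary words}

We carry out Step III and prove Proposition \ref{free}. Fix a transverse shift of each junction $(h^{\pm1},\eps,\eps')$. Let $\mathcal J$ be the finite set consisting of these shifts and their opposites, and let $R$ be a transversality constant for all of them.

Apply Lemma \ref{shrink} with $\kappa_1=\kappa+3$ to obtain a sufficiently large $s$. Put
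$$R_2=\lceil\log^{\kappa+1}s\rceil,\qquad n_*=R+R_2+r+t_0(s).$$
A {\em chain} is a sequence $\gamma_0,\dots,\gamma_n$ of balanced elements, divided into consecutive segments, with the following properties. Each segment has a direction $\delta=\pm1$, and within it $\gamma_{j-1}^{-1}\gamma_j=f^\delta$. A segment of direction $-\eps$ is linked to the next segment, of direction $\eps'$, by one step $k$ with $(k,\eps,\eps')\in\mathcal J$. All segments except the first and last have length at least $n_*$.

The reverse of a chain is a chain. At its two ends we attach the fields $\gamma_0E^{-\delta}$ and $\gamma_nE^{\delta'}$, where $\delta$ and $\delta'$ are the directions of the first and last segments. We denote them by $\gamma_0E$ and $\gamma_nE$.

\begin{Lemma}\label{chain}
Suppose that the first segment of a chain has length at least $R_2$. Then each witness of $\gamma_0E$ extends to a place at which $\gamma_0K\cdots\gamma_nK\cdot\gamma_nE$ is unramified over $\gamma_0K$.
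\end{Lemma}
\begin{proof}
We use induction on $n$. Take $P=\gamma_0E$ and target $\Xi$, and number the steps of each segment from its beginning.

All steps of the first segment are free, by Proposition \ref{witness}(i). In the second segment, the steps from $R$ onwards are free by transversality. In a later segment, a step $\gamma_{j-1}\to\gamma_j$ numbered at least $R_2+r$ is free. This follows from the induction hypothesis for the reversed chain $\gamma_{j-r},\dots,\gamma_0$, and Proposition \ref{witness}(iii). Mark all these steps.

We estimate the forbidden sets, working back from the end. By (\ref{cost}), a run of at most $R_2+r+1$ unmarked steps turns a set of size at most $2s$ into one of size at most $2s\exp(O(R_2))\le Q(s)$. By Lemma \ref{shrink}, the marked steps of an interior segment bring the size back to at most $2s$. Along the marked steps of the last segment the size is also at most $2s$, because $|\Xi|\le s$.

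There are at most $R+1$ unmarked steps immediately after the first segment, and $R$ does not depend on $s$. So the forbidden set at the end of the first segment has size at most $s^2$. As $R_2\ge\log^\kappa(s^2)$, Lemma \ref{escape} shows that the vertex of a witness is not forbidden. Lemma \ref{steer} now applies.
\end{proof}

\begin{Corollary}\label{open}
If the first segment of a chain has length at least $R_2+r$, then $\gamma_0\ne\gamma_n$.
\end{Corollary}
\begin{proof}
Apply Lemma \ref{chain} to $\gamma_r,\dots,\gamma_n$, and then Proposition \ref{witness}(iii). Adjoining $\gamma_0K$ to $\gamma_1K\cdots\gamma_nK$ gives an extension of degree $d\ge2$.
\end{proof}

Consider a nontrivial reduced word in $f^n$ and $hf^nh^{-1}$. It is conjugate either to a nonzero power of $f$, or to an element
$$f^{m_0}h^{\pm1}f^{m_1}\cdots h^{\pm1}f^{m_q},\qquad |m_i|\ge\lfloor n/2\rfloor .$$
The latter form is obtained by reducing the word cyclically and cutting it in the middle of a power of $f$. Replace each letter $h^{\pm1}$ by the chosen shift of its junction. This shortens the adjacent powers by bounded amounts and leaves the product unchanged.

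For $n$ large, independently of the word, the prefixes of the resulting expression form a chain to which Corollary \ref{open} applies. So the product is not the identity. This establishes Proposition \ref{free}, and with it Theorem \ref{main}.

\section{Groups of Nash diffeomorphisms}

We give the circle its usual Nash structure, as a subset of $\R^2$.

\begin{Theorem}
(i) A group of Nash diffeomorphisms of the circle, or of $[0,1]$, is virtually metabelian or contains a nonabelian free group.
\newline
(ii) A group of Nash diffeomorphisms of $\R$ is solvable or contains a nonabelian free group.
\end{Theorem}
\begin{proof}
Let $\Gamma$ be such a group, with no nonabelian free subgroup. We may assume that it preserves orientation.

\vspace{2mm}
\noindent
(i) Suppose $\Gamma$ has a finite orbit, as it always does on $[0,1]$. Then a subgroup of finite index fixes a point. By analytic continuation, this subgroup embeds in the group of algebraic germs at that point. It is metabelian by Theorem \ref{main}.

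Otherwise $\Gamma$ acts on the circle without finite orbits. Margulis's theorem \cite{Margulis} says that a group of homeomorphisms of the circle with no nonabelian free subgroup preserves a probability measure. The rotation number is then a homomorphism, and its kernel fixes the support of the measure pointwise (see \cite{Ghys}). The support is infinite, so the kernel is trivial by analyticity. Thus $\Gamma$ is abelian.

\vspace{2mm}
\noindent
(ii) An element of $\Gamma$ is determined by its germ at $+\infty$. This is an algebraic Puiseux series with leading term $ax^q$, where $a,q>0$. The leading terms form a metabelian group, so the elements of $\Gamma''$ have leading term $x$. For a suitable $m$, the coordinate $x^{-1/m}$ identifies any given finitely generated subgroup of $\Gamma''$ with a subgroup of $\A$. By Theorem \ref{main}, all these subgroups are metabelian. Hence $\Gamma''$ is metabelian, and $\Gamma$ is solvable.
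\end{proof}

\end{document}
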